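\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tO}{\tilde{O}}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\lead}{lead}
\newcommand{\Link}{\textsc{Link}}
\newcommand{\Search}{\textsc{Search}}

\title{Blocking Flows for Matroid Parity:\\ Deterministic $\tO(mn^{2/3})$ Time for Graphic Matroids\\ and $O(mn^{1.55})$ for Linear Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the ``matroid parity'' problem, the $2m$ elements of a matroid of rank $n$ are grouped into $m$ pairs, and we seek a largest collection of pairs whose union is independent. The classical deterministic algorithms of Gabow and Stallmann augment the solution one pair at a time. They take $\tO(mn)$ time on graphic matroids and $O(mn^{\omega})$ time on linear matroids.

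We show how to augment along a whole \emph{blocking flow} at once. This gives a deterministic $\tO(mn^{2/3})$-time algorithm for graphic and cographic matroids. For linear matroids over any field, it gives a deterministic algorithm with $O(\sqrt n)$ phases and $O(mn^{1.55})$ field operations. Thus the phase method of Hopcroft and Karp extends to linear matroid parity.
\end{abstract}

\section{Introduction}

Consider a matroid of rank $n$ whose $2m$ elements are partitioned into $m$ pairs, called \emph{lines}. A \emph{matching} is a set of lines whose union is independent, and the \emph{matroid parity} problem asks for a largest matching. In the graphic case the elements are the edges of a multigraph, and the chosen lines must form a forest. The problem generalizes both graph matching and matroid intersection. Lov\'asz~\cite{Lov80} solved it in polynomial time for linear matroids.

In the mid-1980s, Gabow and Stallmann gave deterministic algorithms that take $\tO(mn)$ time\footnote{The $\tO(\cdot)$ notation suppresses factors polylogarithmic in $m$, and $\omega$ is the matrix multiplication exponent.} for graphic matroids~\cite{GS85} and $O(mn^\omega)$ time for linear matroids~\cite{GS86}. Both perform up to $n/2$ augmentations, with a fresh search for each. For graph matching~\cite{HK73,MV80} and matroid intersection~\cite{GS85,Cun86,GX96}, it has long been known how to perform many shortest augmentations after a single search. Can the same be done for matroid parity?

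We answer this question positively, and obtain the following two results.

\begin{theorem}\label{thm:graphic}
Given a multigraph, matroid parity in its graphic or cographic matroid can be solved deterministically in $\tO(mn^{2/3})$ time.
\end{theorem}

\begin{theorem}\label{thm:linear}
Given an $n\times 2m$ matrix of rank $n$ over any field, matroid parity on its columns can be solved deterministically in $O(\sqrt n)$ phases, using $O(mn^{1.55})$ field and word operations in total.
\end{theorem}

\paragraph{Remark.}
Known reductions turn Theorem~\ref{thm:graphic} into deterministic $\tO(|V|^{5/3})$-time algorithms for minimum feedback vertex set in cubic graphs~\cite{UKG88} and for the maximum genus of bounded-degree graphs~\cite{FGM88}. The main text proves Theorem~\ref{thm:graphic}. Its structural part holds over any field, and Appendix~\ref{app:linear} derives Theorem~\ref{thm:linear} from it.

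\paragraph{Other Related Work.}
Two recent preprints are closest to ours. Hamada and Iwata~\cite{HI26} give a shortest augmenting path algorithm for linear matroid parity. They combine the Gabow--Stallmann and Micali--Vazirani approaches and extend Cunningham's bound on path lengths, so these two ingredients should be credited to them. Terao~\cite{Ter26} breaks the $mn$ barrier for graphic matroids. We have seen only excerpts of these preprints and could not check their exact bounds, so we state no numerical comparison with them. We use no result from either. Note that Theorem~\ref{thm:linear} is polynomially below the $mn^2$ cost of scanning the matrix once per augmentation.

With randomization, Cheung, Lau and Leung~\cite{CLL14} solve the linear case in $O(mn^{\omega-1})$ time, which is faster than Theorem~\ref{thm:linear}. Randomized algebraic methods~\cite{Lov79} also find the optimal \emph{value} for very dense graphs faster than Theorem~\ref{thm:graphic}.

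Our plan follows the algorithm of Bhattacharya, Farokhnejad and Wang~\cite{BFW26} for minimum degree spanning trees (see also~\cite{BFSW26}). We borrow several further ideas. Tips, and combinations of two tips, come from~\cite{GS86}. Levels and the search with two tokens come from~\cite{MV80}. Our weights play the role of the dual variables in~\cite{Gab17,IK22}. Folding a network at its middle is due to Goldberg and Karzanov~\cite{GK04}, and batching the updates of each layer follows~\cite{GX96,BMNT23}.

\section{Notations and Preliminaries}

Fix a representation of the matroid over a field $\F$. We add a parallel copy of every element of one base, and call the new elements \textbf{singletons}. (In the cographic case this subdivides edges.) We maintain a matching $M$ and a set $S$ of singletons such that $T:=M\cup S$ is a base, starting from $M=\emptyset$. A singleton that leaves $S$ is ignored from then on.

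An \textbf{item} is a line or a member of $S$. We identify a set of items with its set of elements, and $|P|$ counts the items of $P$. Let $E$ be the set of all elements of items. Let $C$ be the $T\times(E\setminus T)$ \emph{fundamental matrix}, which expresses the other elements in the base $T$. Define an alternating form $A$ on $\F^E$ by $A(b,e)=-A(e,b)=C_{be}$ for $b\in T$ and $e\notin T$, and by zero on all other pairs of elements.

A \textbf{$k$-augmentation} is a set $X$ of items, exactly $2k$ of them singletons, such that $T\triangle X$ is a base. Its \textbf{length} is its number of lines. \textbf{Applying} $X$ replaces $T$ by $T\triangle X$, and increases $|M|$ by $k$.

\begin{observation}\label{obs:compose}
Suppose that $X$ is a $k$-augmentation, and that $X'$ is a $k'$-augmentation once $X$ has been applied. Then $X\triangle X'$ is a $(k+k')$-augmentation for the original base.
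\end{observation}

\begin{lemma}\label{lem:deficit}
If a maximum matching has $|M|+f$ lines, then there is an $f$-augmentation of length at most $n$.
\end{lemma}
\begin{proof}
Write all vectors in the base $T$. Let $Y=\sum z_L(bc^\top-cb^\top)$, summed over the lines $L=\{b,c\}$, with indeterminates $z_L$. For $I\subseteq T$, the Pfaffian of $Y[I,I]$ is nonzero iff some set $J$ of $|I|/2$ lines makes $J\cup(T\setminus I)$ a base; this is the expansion of Lov\'asz~\cite{Lov79}. Hence $Y$ has rank $2|M|+2f$, and $Y[M,M]$ is nonsingular. Extend the rows $M$ to a row basis $I$. Since $Y$ is skew-symmetric, $Y[I,I]$ is nonsingular. For the resulting $J$, the set $(M\triangle J)\cup(I\cap S)$ is an $f$-augmentation of length at most $2|J|\le n$.
\end{proof}

\subsection{Basic Building Blocks: Partial Pfaffians and Split Pairs}

For an alternating form $A$, define a linear map $\gamma_A$ on the exterior algebra of $\F^E$ as follows. The image of $v_1\wedge\dots\wedge v_s$ is a sum over all sets of disjoint index pairs $i<j$. Each term is the product of the values $A(v_i,v_j)$, times the wedge of the unpaired vectors, times the sign of the permutation that moves the pairs to the front. Expanding the products gives $\gamma_{A+A'}=\gamma_A\gamma_{A'}$. The scalar component of $\gamma_A(v_1\wedge\dots\wedge v_s)$ is the Pfaffian of $(A(v_i,v_j))$, denoted by $\pf(v_1\wedge\dots\wedge v_s)$.

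For a set $X$ of items, let $\omega_X$ be the wedge of its elements, and let $\Gamma(X):=\gamma_A(\omega_X)$. Then $\pf(\omega_X)=\pm\det C[X\cap T,X\setminus T]$, read as zero if the submatrix is not square. So $\pf(\omega_X)\ne0$ iff $T\triangle X$ is a base.

Next, consider two columns of a matrix whose rows are partitioned into classes. Two rows form a \textbf{split pair} if they lie in different classes and their $2\times2$ minor is nonzero.

\begin{observation}\label{obs:split}
If two independent rows $x,y$ lie in one class, then every nonzero row outside that class forms a split pair with $x$ or with $y$. So, if there is no split pair, either the two columns have rank at most one or all their nonzero rows lie in one class.
\end{observation}

\section{Technical Overview}

The key idea of~\cite{BFW26} is to treat the growth of a forest as a blocking flow computation. While $f$ improvements are missing, some of them have length $O(n/f)$. One builds layers, searches backwards for many short improvements, and retires the pieces that each one touches. A blocking set is then shown to be polynomially large. Three challenges arise when we carry this over to matroid parity.

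\medskip\noindent\textbf{Challenge I: Building the Layers.}
Augmentations are governed by Pfaffians, and terms may cancel. We group lines into \emph{blossoms}. To leading order, the partial Pfaffian of any subset of a blossom is $t\wedge r$, for a fixed entrance $t$ and some exit $r$. Shortest augmentations then correspond to flows in a layered network of size $O(m)$.

\medskip\noindent\textbf{Challenge II: Finding a Blocking Flow.}
A flow must have a nonsingular matrix between every two consecutive layers, and it must start from pairs of vertices. We search backwards with two tokens. Each failed step kills a vertex or merges two classes of vertices that cannot be routed together. Hence $O(m)$ steps suffice.

\medskip\noindent\textbf{Challenge III: Updating the Network.}
Each new path changes every layer by a Schur complement. For graphic matroids we read these complements off the updated spanning forest. This works only for blossoms that the flow has not touched, so we retire the touched ones. As a result we need $\tO(\ell)$ rounds for each length $\ell$, and balancing $\ell^2$ against $n/\ell$ gives the exponent $2/3$. With explicit matrices nothing has to be retired, and one round per length suffices. We do not know whether $\tO(m\sqrt n)$ is attainable for graphic matroids.

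\section{Configurations and Their Networks}

Fix an odd number $\ell=2q-1$. For a set $P$ of items, let
\[
\cost(P):=\#\{\text{lines in }P\}-\tfrac{\ell}{2}\cdot\#\{\text{singletons in }P\}.
\]

\begin{definition}[Configuration]\label{def:conf}
A \textbf{configuration of order $\ell$} partitions the items into \textbf{parts}, each of which is a \textbf{free line} or a \textbf{blossom}. A blossom holds at most one singleton, and is a \textbf{root} if it holds one. Each blossom $B$ comes with the following data.
\begin{itemize}
\item A \textbf{base level} $a(B)$, which is zero for roots and positive otherwise.
\item Unless $B$ is a root, an element $t_B$ of $B$, called its \textbf{tip}.
\item A list of vectors in $\F^B$, called \textbf{ports}. A port $r$ has at most two nonzero coordinates and an integer \textbf{level} $\lambda(r)$.
\end{itemize}
Let $R_{B,i}$ be the span of the ports of level $i$. We require $\F^B=\langle t_B\rangle\oplus\bigoplus_iR_{B,i}$, without the first summand for a root. Assign the \textbf{weight} $\pi=\ell/2-a(B)+1$ to $t_B$, the weight $i-\ell/2$ to $R_{B,i}$, and the weight $1/2$ to the span of a free line. Weights add under wedge products. Let $\lead(P)$ be the component of $\Gamma(P)$ of weight $\cost(P)$. The following must hold.
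\begin{enumerate}
\item[(C1)] We have $a(B)\le q-1$, and $a(B)\le\lambda(r)\le\ell-1-a(B)$ for every port $r$ of $B$. Ports of even level are supported in $T$, and ports of odd level outside $T$. Each tip $t_B$ has a \textbf{parent}: a port $x$ of level $a(B)-1$ with $A(x,t_B)\ne0$.
\item[(C2)] If homogeneous vectors $x,y$ lie in different parts and $A(x,y)\neq0$, then $\pi(x)+\pi(y)\ge0$.
\item[(C3)] For $\emptyset\ne P\subseteq B$, no component of $\Gamma(P)$ has weight above $\cost(P)$. Moreover, $\lead(P)=t_B\wedge r$ for some possibly zero $r$ in some $R_{B,i}$. For a root, $\lead(P)=r$, with $r=0$ if $P$ misses the singleton.
\item[(C4)] Each port $r$ has a \textbf{chain} $P(r)\subseteq B$ such that $\lead(P(r))$ is a nonzero multiple of $t_B\wedge r$ (of $r$, for a root).
\end{enumerate}
\end{definition}

Comparing weights gives $|P(r)|=\lambda(r)-a(B)+1$. We call tips, ports and elements of free lines \textbf{real vectors}. A real vector $v$ has \textbf{index} $\ell/2-|\pi(v)|\in[0,q-1]$. It is a \textbf{row} if $\pi(v)<0$, and a \textbf{column} otherwise. So the rows of index $i$ are the ports of level $i<q$. The columns of index $i$ are the tips with $a(B)=i+1$, the ports of level $\ell-i$, and, if $i=q-1$, the elements of free lines.

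Let $A_=$ be the form that agrees with $A$ on homogeneous vectors from different parts whose weights sum to zero, and vanishes on all other homogeneous pairs. Write $\gamma_=$ for $\gamma_{A_=}$.

\begin{lemma}\label{lem:expand}
For every set $X$ of items, $\Gamma(X)$ has no component of weight above $\cost(X)$, and
\[
\lead(X)=\pm\gamma_=\Big(\bigwedge_{\text{parts }B}\lead(X\cap B)\Big).
\]
\end{lemma}
\begin{proof}
Split $A$ into its blocks inside parts and the remainder $A^\circ$. Then $\Gamma(X)=\pm\gamma_{A^\circ}(\bigwedge_B\Gamma(X\cap B))$. By (C3), the argument of $\gamma_{A^\circ}$ has no component above $\cost(X)$. By (C2), pairing two vectors never raises the weight, and preserves it only if their weights sum to zero.
\end{proof}

A \textbf{selection} $\sigma$ is a set of parts, with one port chosen in each selected blossom. Its vectors are the chosen ports, the tips of the selected blossoms, and the elements of the selected free lines. Let $X(\sigma)$ be the union of the chains of the chosen ports and the selected free lines. Let $w_i$ be the wedge of the vectors of $\sigma$ of index $i$, and let $D_i(\sigma)$ be the matrix of $A$ between the rows and the columns among them. A tip and a port of one blossom have positive total weight, so these rows and columns come from different parts. Thus (C4) and Lemma~\ref{lem:expand} give
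\begin{equation}\label{eq:sel}
\lead(X(\sigma))=\text{a nonzero multiple of }\bigwedge_i\gamma_=(w_i).
\end{equation}
If $D_i(\sigma)$ is square, then the scalar component of $\gamma_=(w_i)$ is $\pm\det D_i(\sigma)$. We call $\sigma$ \textbf{feasible} if every $D_i(\sigma)$ is square and nonsingular (possibly empty).

\begin{lemma}\label{lem:sel}
Suppose that a configuration of order $\ell$ is given.
\begin{enumerate}
\item Every $k$-augmentation has length at least $k\ell$.
\item If $\sigma$ is feasible and has $2k$ roots, then $X(\sigma)$ is a $k$-augmentation of length $k\ell$.
\item If $X$ is a $k$-augmentation of length $k\ell$, then some feasible selection with $2k$ roots selects exactly the parts that meet $X$. Its port in a blossom $B$ has level $a(B)+|X\cap B|-1$. If $X\cap B$ is the chain of a given port, then that port can be the chosen one.
\end{enumerate}
\end{lemma}
\begin{proof}
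Scalars have weight zero, so $\pf(\omega_X)\ne0$ forces $\cost(X)\ge0$. This is the first statement. The weights of the vectors of a feasible selection cancel, so $\cost(X(\sigma))=0$, and the second statement follows from~\eqref{eq:sel}.

For the third, $\cost(X)=0$, so $\pf(\omega_X)$ is the scalar component of $\lead(X)$. In Lemma~\ref{lem:expand}, write each vector $r$ from (C3) as a combination of ports of its level. Use the given port alone when $X\cap B$ is its chain. By multilinearity, some choice of ports has $\prod_i\det D_i\ne0$.
\end{proof}

\paragraph{The network.}
Let $h(B)$ be the largest level of a port of $B$. A blossom has \textbf{forward cells} $B_i$ for $a(B)\le i\le\min(h(B),q)$. If $h(B)\ge q$, it also has \textbf{backward cells} $\bar B_i$ for $\ell+1-h(B)\le i\le q$. The subscript is the \textbf{depth} of the cell. A free line has two forward cells of depth $q$, one for each element. The \textbf{terminal pairs} are the pairs $\{B_q,\bar B_q\}$ and the pairs of cells of free lines.

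Every real vector is \textbf{owned} by a cell. A port of level $i<q$ is owned by $B_i$, and a port of level $\lambda\ge q$ by $\bar B_{\ell+1-\lambda}$. The tip is owned by $B_{a(B)}$, and an element of a free line by its own cell. Two consecutive cells $B_i,B_{i+1}$ (or $\bar B_i,\bar B_{i+1}$) are joined by a \textbf{wire}. A wire is a new row of index $i$, owned by the lower cell, together with a new column of index $i$, owned by the upper cell.

Let $N_i$ be the matrix on all rows and columns of index $i$. It equals $A$ on real vectors, has a $1$ between the two ends of each wire, and is zero elsewhere.

The \textbf{network} has layers $V_0,\dots,V_{3q}$. Layer $V_{3i}$ consists of the cells of depth $i$. Layers $V_{3i+1}$ and $V_{3i+2}$ consist of the rows and the columns of index $i$. Between consecutive layers there is a $V_{j-1}\times V_j$ matrix $Q_j$. It is $N_i$ between rows and columns, and the incidence matrix of ownership otherwise.

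\begin{definition}[Flow]
A \textbf{flow} of \textbf{value} $k$ is a vertex set $\Phi$ with $2k$ vertices in every layer, such that $\Phi\cap V_{3q}$ is a union of terminal pairs and every $Q_j[\Phi,\Phi]$ is nonsingular. A flow is \textbf{blocking} if no other flow contains it.
\end{definition}

\begin{observation}\label{obs:flow}
Flows of value $k$ correspond bijectively to feasible selections with $2k$ roots.
\end{observation}
\begin{proof}
The incidence matrices force the owner of each used row or column to be used. They also force each used cell to use exactly one row (unless its depth is $q$) and exactly one column (unless its depth is $0$). A wire is used at both ends or at neither.

So the used vertices of a blossom form at most one track, which starts at the tip (at $B_0$ for a root) and climbs the forward cells. It either ends in a port of level below $q$, or passes the terminal pair and descends the backward cells to a port. Deleting the wires from $N_i[\Phi,\Phi]$ leaves $D_i$. The converse is the same construction read backwards.
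\end{proof}

The \textbf{residual matrices} of a flow $\Phi$ are the Schur complements
\[
Q_j^\Phi:=Q_j-Q_j[\cdot,\Phi]\,Q_j[\Phi,\Phi]^{-1}Q_j[\Phi,\cdot].
\]
They vanish on the rows and columns of $\Phi$. A \textbf{double path} consists of two vertices in each layer, ends in a terminal pair, and has nonzero $2\times2$ minors in all residual matrices. By Schur's determinant formula, adding a double path to $\Phi$ gives a flow.

\section{Our Algorithm}

The algorithm rests on three lemmas. Lemma~\ref{lem:key} is proved in Section~\ref{sec:key}. The other two are proved in Sections~\ref{sec:one} and~\ref{sec:two}, except for their running times, which are established in Section~\ref{sec:impl}. These running times are for graphic and cographic matroids.

\begin{lemma}\label{lem:key}
If the network has a flow of value $\mu$, then every blocking flow has value at least $\mu/(6q)$.
\end{lemma}

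\begin{lemma}\label{lem:one}
In $\tO(m)$ time, we can either certify that $M$ is maximum, or compute a configuration whose network has $O(m)$ vertices and a flow of value one. Afterwards, $X(\sigma)$ can be listed in $\tO(m)$ time for any selection $\sigma$.
\end{lemma}

\begin{lemma}\label{lem:two}
Given this configuration and an integer $\beta\ge1$, we can compute a blocking flow in $\tO(m(\beta^2+k/\beta))$ time, where $k$ is its value.
\end{lemma}

\subsection{Description of Our Algorithm}

We start from $M=\emptyset$ and work in \textbf{rounds}. A round has three steps.
\begin{itemize}
\item \textbf{Phase I.} Call Lemma~\ref{lem:one}, and stop if $M$ is maximum. Otherwise, let $\ell$ be the order of the configuration.
\item \textbf{Phase II.} Call Lemma~\ref{lem:two} with $\beta:=\lceil n^{1/3}/\ell\rceil$.
\item Apply $X(\sigma)$, where $\sigma$ is the selection of the blocking flow.
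\end{itemize}

\subsection{Analysis of Our Algorithm: Proof of Theorem~\ref{thm:graphic}}\label{sec:analysis}

By Lemma~\ref{lem:sel}, the order $\ell$ of a round is the length of a shortest $1$-augmentation. Suppose that the round applies a $k$-augmentation, where necessarily $k\ge1$. If a $1$-augmentation of length $\ell'$ exists afterwards, then Observation~\ref{obs:compose} gives $k\ell+\ell'\ge(k+1)\ell$. So the order never decreases.

Let $\mu\le n$ be the largest number for which a $\mu$-augmentation of length $\mu\ell$ exists. By Lemma~\ref{lem:sel}, Observation~\ref{obs:flow} and Lemma~\ref{lem:key}, we have $k\ge\mu/(6q)$. By Observation~\ref{obs:compose}, the round decreases $\mu$ by at least $k$. So there are $\tO(\ell)$ rounds of order $\ell$.

By Lemmas~\ref{lem:deficit} and~\ref{lem:sel}, at most $n/\ell$ lines are missing when a round of order $\ell$ starts. Fix a power of two $D\le n$. The rounds with $D\le\ell<2D$ have total value at most $n/D$, and their number is $\min(\tO(D^2),n/D)$. If $D\le n^{1/3}$, then $\beta=\Theta(n^{1/3}/D)$, and these rounds take
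\[
\tO\Big(D^2\cdot m\beta^2+\frac{n}{D}\cdot\frac{m}{\beta}\Big)=\tO(mn^{2/3})
\]
time. If $D>n^{1/3}$, then $\beta=1$, and they take $\tO(mn/D)=\tO(mn^{2/3})$ time. Summing over $D$ proves the theorem.

\section{Key Property of a Blocking Flow: Proof of Lemma~\ref{lem:key}}\label{sec:key}

Let $\Psi$ be a flow of value $\mu$, and let $\Phi$ be a blocking flow of value $k$. Each $Q_j^\Phi[\Psi,\Psi]$ differs from a nonsingular matrix of order $2\mu$ by a matrix of rank at most $2k$. So the product of these $3q$ matrices has rank at least $2\mu-6kq$.

Suppose that the two columns of some terminal pair are independent in this product. Then the Cauchy--Binet formula yields a double path, which is impossible since $\Phi$ is blocking. Hence the product has rank at most $\mu$, and $\mu\le6kq$. \qed

\section{Phase I: Computing the Configuration}\label{sec:one}

There is a trivial configuration of order $1$. All lines are free, and every singleton is a root whose only port is the singleton itself, at level $0$. A \textbf{step} takes a configuration of order $\ell$, and either detects a flow of value one or produces a configuration of order $\ell+2$. We repeat steps until a flow is detected. If the order exceeds $n$, then $M$ is maximum by Lemmas~\ref{lem:deficit} and~\ref{lem:sel}.

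\subsection{Description of a Step}

A step uses only forward cells. Each forward cell $u$ of depth $j\ge1$ owns exactly one column $c_u$, and we write $N(x,u):=N_{j-1}(x,c_u)$. For $j<q$ this column is nonzero, because tips have parents.

We partition the cells of each depth into \textbf{classes}, which initially have one cell each. A row belongs to the class of its owner. Parts that have cells in a common class are placed in the same \textbf{group}, transitively. The following procedure takes two cells of the same depth $j$ from different classes.

\medskip\noindent$\Link(u,v)$:
\begin{enumerate}
\item If $j=0$, end Phase I and return the current configuration.
\item Merge the classes of $u$ and $v$, and \textbf{record} the pair $(u,v)$.
\item While the columns $c_u,c_v$ have a split pair $x,y$, call $\Link$ on the owners of $x$ and $y$.
\end{enumerate}

The step makes two kinds of initial calls.
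\begin{enumerate}
\item[(i)] For each free line with a nonzero column, call $\Link$ on its two cells. All other free lines stay free and are ignored below.
\item[(ii)] A \textbf{bridge} consists of ports $r$ of $B$ and $r'$ of $B'$, with $B,B'$ in different groups, such that $\lambda(r)\ge q$, $\lambda(r)+\lambda(r')=\ell$ and $A(r,r')\ne0$. While a bridge exists, call $\Link(B_j,B'_j)$ for $j=\lambda(r')$. The cell $B_j$ exists, since (C1) gives $a(B)<j<q$.
\end{enumerate}

\begin{claim}\label{cl:witness}
For each call $\Link(u,v)$ at depth $j$, there is a selection $\sigma(u,v)$ with the following properties. It contains the parts of $u$ and $v$, and all its other blossoms have base level above $j$. The matrix $D_i$ is square and nonsingular for every $i\ge j$. Its only vectors of index below $j$ are the tips of the parts of $u$ and $v$ (the two elements, if $u,v$ are the cells of a free line).
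\end{claim}
\begin{proof}
For an initial call, select the free line, or the two blossoms with the ports $r,r'$. Now suppose that $\Link(u,v)$ makes a call for the split pair $x,y$. For each real row among $x,y$, add its blossom to $\sigma(u,v)$, with that port.

Since the minor is nonzero, a wire's row is among $x,y$ iff its column is among $c_u,c_v$. Deleting such wires from the minor leaves $D_{j-1}$, which is therefore nonsingular. The added blossoms are new. Indeed, a previously selected blossom that has a cell of depth $j-1$ contributes a wire column. That cell then owns the wire row among $x,y$, and $x,y$ have different owners.
\end{proof}

In particular, a call at depth $0$ yields a feasible selection with two roots, and so a flow of value one. From now on, assume that no such call occurs.

\subsection{Forming the New Blossoms}

A class is \textbf{open} if it has depth $0$, or if all its columns are real and together have rank one. Otherwise it is \textbf{closed}.

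\begin{claim}\label{cl:closed}
All nonzero rows of the columns of a closed class lie in a single class.
\end{claim}
\begin{proof}
The recorded pairs form a spanning tree of the class. By Observation~\ref{obs:split}, the nonzero rows of a recorded pair of rank two lie in one class. This settles the class of a free line. In every other class all columns are nonzero, so the two columns of a recorded pair of rank one have the same support. If some recorded pair has rank two, the claim therefore spreads along the spanning tree.

If no recorded pair has rank two, then all columns are proportional. A wire column is proportional to no other column here, so the closed class is a single cell with a wire column.
\end{proof}

Let each closed class point to the class given by Claim~\ref{cl:closed}. This arranges the classes into trees, each with exactly one open class, located at its lowest depth. Because of the wires, all forward cells of a part lie in one tree. Hence each group lies in one tree.

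For each tree, we merge its parts into one new blossom. Let $K$ be the open class of the tree, and let $a$ be its depth. The new blossom has base level $a$. If $a=0$, then $K$ is a single cell and the new blossom is a root. Otherwise, we take any nonzero column $t$ of $K$ as the tip, and a row on which it is nonzero as its parent.

All old ports keep their levels. Every recorded pair $(u,v)$ of depth $j$ creates ports of level $\ell+1-j$, as follows.
\begin{itemize}
\item If exactly one of $c_u,c_v$ is real, it becomes a port, unless it already is one.
\item If both are real, choose one or two rows $x$ that form a row basis of these two columns. Each of them gives the port $N(x,v)\,c_u-N(x,u)\,c_v$.
\end{itemize}
Real columns of forward cells are elements, so each new port has at most two nonzero coordinates.

\begin{claim}\label{cl:span}
The new ports of a closed class span all its real columns. The new ports of an open class of positive depth span the hyperplane formed by the combinations of its columns that vanish on all rows.
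\end{claim}
\begin{proof}
In an open class with $s$ cells, each of the $s-1$ recorded pairs gives a vector of the hyperplane. These vectors are independent because the pairs form a tree.

In a closed class, call a cell \emph{good} if its column is a wire or lies in the span of the new ports. The class contains a wire or a recorded pair of rank two, so it has a good cell. A recorded pair of rank two makes both its cells good. A recorded pair of rank one gives a port with two nonzero coefficients, so one of its cells is good iff the other is. Hence all cells are good.
\end{proof}

\subsection{Correctness of a Step}

Claim~\ref{cl:span} gives the direct sum required by Definition~\ref{def:conf}. A column of a forward cell of depth $j$ has weight $\ell/2-j+1$, and so does a port of level $\ell+1-j$. Thus the new decomposition induces the same grading of order $\ell$ as the old one. Raising the order to $\ell+2$ then adds $1$ to the weight of each new tip, and subtracts $1$ from the weight of each port.

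\medskip\noindent\textbf{Property (C1).}
A new port from depth $j$ has $a\le j\le q$, so its level lies between $q$ and $\ell+1-a$. The bounds for old ports persist, since base levels do not increase.

Consider a real column of a cell of depth $j$ in a tree. It, or its mate in a free line, has a nonzero entry with a port of level $j-1$. So it lies in $T$ iff $j$ is even. Since $\ell+1-j\equiv j\pmod 2$, the parity condition holds.

\medskip\noindent\textbf{Property (C2).}
Only pairs that contain a port can be violated, and the weight sum of a port and a tip is unchanged. Use the weights of order $\ell$. The sum for a port and a free element is an integer. The sum for two ports with a nonzero entry is even, by (C1). So it suffices to exclude nonzero entries of sum zero for these two kinds of pairs.

For a port and a free element, rule (i) does this. For two old ports in different trees, rule (ii) does it. The remaining case is a row of index $j-1$ and a new port from depth $j$. If that port comes from an open class, it vanishes on all such rows. If it comes from a closed class, its nonzero rows lie in the same tree.

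\medskip\noindent\textbf{Property (C3).}
Let $P\ne\emptyset$ lie in a new blossom. By Lemma~\ref{lem:expand}, no component of $\Gamma(P)$ exceeds $\cost(P)$ in order $\ell$. Raising the order lowers $\cost(P)$ by $1$ if $P$ contains the singleton, and leaves it unchanged otherwise.

Expand $\Gamma(P)$ in a basis adapted to the new decomposition. Its monomials contain $t$ at most once, and have odd degree iff $P$ contains the singleton. So no monomial gains weight relative to the cost. The only ones that do not lose are $1$, $t\wedge r$, and, in a root, $r$. The monomial $1$ has weight zero, whereas a nonempty set of lines has positive cost. This proves (C3). It also shows that
\begin{equation}\label{eq:keep}
\text{the new $\lead(P)$ consists of the terms $t\wedge r$ (for a root, $r$) of the old $\lead(P)$.}
\end{equation}

\medskip\noindent\textbf{Property (C4).}
Let $x$ be a port of an old blossom in the tree. Its \textbf{stem} is the selection that chooses $x$, then the parent of the tip of the blossom of $x$, and so on. It stops at a blossom whose lowest cell lies in $K$. Base levels strictly decrease along the stem, and Claim~\ref{cl:closed} keeps it inside the tree.

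The new chain of a port $r$ is $X(\sigma)$, for the following selection $\sigma$ of old parts.
\begin{enumerate}
\item If $r$ is old, $\sigma$ is the stem of $r$.
\item If $r=c_u$ and $c_v$ is a wire, $\sigma$ is $\sigma(u,v)$ together with the stem of the parent of the tip of the blossom of $v$. This stem is omitted if that blossom has its lowest cell in $K$.
\item If $r$ comes from a row $x$ and two real columns of a closed class, $\sigma$ is $\sigma(u,v)$ together with the stem of $x$.
\item If $r$ comes from the open class, $\sigma$ is $\sigma(u,v)$.
\end{enumerate}
In cases 2 and 3, the blossoms of the stem have smaller base levels than those of $\sigma(u,v)$, so no part is selected twice. All selected parts lie in the tree, since a recorded pair that makes a further call has rank two and hence a closed class.

In cases 1--3, every $D_i(\sigma)$ is square and nonsingular, with two exceptions. First, if $a\ge1$, then index $a-1$ has a single vector $c$, which is a nonzero column of $K$. Second, there is one further index that has the single vector $r$ (cases 1 and 2), or the three vectors $x,c_u,c_v$ (case 3). In case 1 this index is at least the old base level of the blossom of $r$, by (C1). At the further index, the component of $\gamma_=(w_i)$ of degree one is $\pm r$.

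In case 4 the only exception is index $a-1$. There $c_u\wedge c_v$ is a nonzero multiple of $c\wedge r$, for a nonzero column $c$ of $K$.

So, by~\eqref{eq:sel}, the degree-two component of the old $\lead(X(\sigma))$ is a nonzero multiple of $c\wedge r$. For a root, the degree-one component is a nonzero multiple of $r$. Modulo the hyperplane of Claim~\ref{cl:span}, $c$ is a nonzero multiple of $t$. Now (C4) follows from~\eqref{eq:keep}.

\subsection{Size of the Configuration}\label{sec:size}

A class that enlarges the span of the ports by $d$ dimensions creates at most $3d$ ports. So there are $O(m)$ ports, of which $O(n)$ have even level. By (C4), a blossom $B$ has at most $|B|$ forward cells and at most $|B|$ backward cells. Hence the network has $O(m)$ vertices.

At each depth, a tree has fewer recorded pairs than cells. So its recorded pairs below depth $q$ can be charged to the items of its old blossoms other than a largest one. The blossom of each charged item at least doubles in size. At depth $q$, each line is recorded at most once. Thus all steps together record $O(m\log m)$ pairs.

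\section{Phase II: Computing a Blocking Flow}\label{sec:two}

The search in this section works for arbitrary matrices $Q_j$. It maintains a flow $\Phi$, initially empty. All entries below refer to the residual matrices, and the vertices of $\Phi$ are removed from the network. Whenever $\Phi$ grows, we may also delete any vertices that lie in no flow containing $\Phi$.

A set $Z_j\subseteq V_j$ is \textbf{routable} if there are sets $Z_0,\dots,Z_{j-1}$ in the lower layers such that all $Q_i^\Phi[Z_{i-1},Z_i]$ are square and nonsingular. We use two facts.
\begin{enumerate}
\item[(R1)] Subsets of a routable set are routable, by Laplace expansion.
\item[(R2)] Suppose that $Z$ is routable after we add a double path that has the vertices $x,y$ in the layer of $Z$. Then $Z\cup\{x,y\}$ was routable before, by Schur's formula.
\end{enumerate}
Thus a set that is not routable never becomes routable.

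Each vertex is \textbf{live} or \textbf{dead}, and the live vertices of each layer are partitioned into \textbf{classes}. Initially all vertices are live, and each is a class by itself. \emph{All columns are read on live rows only.} The following procedure takes two live vertices of a layer $V_j$ from different classes.

\medskip\noindent$\Search(u,v)$:
\begin{enumerate}
\item If $j=0$, return success.
\item While the columns of $u$ and $v$ in $Q_j^\Phi$ have a split pair $x,y$, call $\Search(x,y)$. Return success as soon as such a call succeeds.
\item If the column of $u$ or $v$ is zero, kill that vertex. Otherwise merge the classes of $u$ and $v$. Return failure.
\end{enumerate}

We go through the terminal pairs once, and call $\Search$ on each pair whose vertices are live and in different classes. On success, the successful calls form a double path. We add it to $\Phi$, and kill the classes of all its vertices.

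\begin{claim}\label{cl:inv}
The following hold at all times.
\begin{enumerate}
\item[(a)] Every routable vertex is live.
\item[(b)] The classes of $V_0$ have one vertex each. For every other class, either its columns have rank at most one, or all their nonzero rows lie in one class.
\item[(c)] No class contains a routable pair.
\end{enumerate}
\end{claim}
\begin{proof}
Statement (c) follows from (a) and (b) by induction on the layer. Indeed, a routable pair has a nonzero minor with a routable pair below it. That pair is live and is not contained in one class, so it is a split pair, contradicting (b).

Killing a vertex with a zero column preserves (a). Removing rows and merging classes of rows preserve (b).

Suppose that $\Search(u,v)$ merges two classes. If the nonzero rows of $u$ and $v$ lie in one class, then by (b) so do those of all columns in both classes. Otherwise, Observation~\ref{obs:split} shows that the two columns are proportional and that their support meets two classes. Then both classes have rank one, with the same direction. In either case (b) holds for the merged class.

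Now suppose that a double path is added. Let $w$ be a classmate of one of its vertices $x$. If $w$ were routable afterwards, then $\{w,x\}$ would have been routable before, by (R2) and (R1). This contradicts (c), so (a) is preserved.

For (b), consider a surviving class of $V_j$, and let $x,y$ be the vertices of the path in $V_{j-1}$. They were live and in different classes. Each new column is a fixed linear function of the old one, so rank at most one is preserved. Suppose instead that the nonzero rows lay in one class $K$. If $K$ contains neither $x$ nor $y$, the columns do not change. If $x\in K$, then $K$ is killed. Each column then becomes a fixed vector times its old entry at $x$, so the rank is at most one. The case $y\in K$ is symmetric.
\end{proof}

At the end, no remaining terminal pair is routable. A flow that strictly contained $\Phi$ would give a routable terminal pair, by Schur's formula and (R1). So $\Phi$ is blocking.

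Every failed call kills a vertex or merges two classes in its own layer, and every successful call puts two vertices into $\Phi$. So there are $O(|V_j|)$ calls in layer $V_j$. In total, there are $O(m)$ requests for a split pair.

\section{Running Time (Implementation Details)}\label{sec:impl}

Orient the edges of the multigraph, and work over $\F_p$ for a prime $p=\Theta(m)$ with a sufficiently large constant. The signed fundamental matrix $C$ is totally unimodular. This also holds for cographic matroids, where it is the negated transpose of a graphic one.

\begin{claim}\label{cl:unit}
Every port can be scaled to have all its coordinates in $\{0,\pm1\}$.
\end{claim}
\begin{proof}
Consider a port $N(x,v)c_u-N(x,u)c_v$. Let $\sigma$ select $x$ and then follow parents all the way to a root. It avoids the parts of $u$ and $v$, because its base levels are smaller. For $c\in\{c_u,c_v\}$, repeat the proof of Lemma~\ref{lem:expand} with $c$ as an additional factor. This gives $\pf(\omega_{X(\sigma)}\wedge c)=\alpha A(x,c)$, with $\alpha\ne0$ independent of $c$. The left side is a minor of $C$ up to sign, so both coefficients of the port lie in $\{0,\pm\alpha^{-1}\}$.
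\end{proof}

We scale each port in this way when it is created. All entries of $A$ between real vectors are then integers of absolute value at most $4$.

\paragraph{Positions.}
Walk around the spanning forest given by $T$ (by its complement, in the cographic case). Give each forest edge a position at each of its two traversals. Give each other edge a position at each of its two ends, when that end is first visited. Represent an element by the formal difference of its two positions, signed by its orientation.

A non-forest edge uses a forest edge in its fundamental cycle iff exactly one of its positions lies between those of the forest edge. So, for vectors $x,c$ on opposite sides of $T$, we have
\begin{equation}\label{eq:pos}
A(x,c)=\pm\sum_{s<s'}x_s\,c_{s'},
\end{equation}
where $s,s'$ range over positions, and the sign depends only on the side of $x$. Each real vector involves at most four positions. Wires and incidence matrices fit the same formula: give each wire and each cell four private consecutive positions, with the row $[1]-[3]$ and the column $[2]-[4]$. We omit free lines that lie on the same side as the rows of index $q-1$, since their columns are zero.

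\begin{claim}\label{cl:find}
We can maintain a set of rows, labeled by classes, under insertions and deletions in $\tO(1)$ time each, and answer the following query in $\tO(d^2)$ time. The query is a column on $d$ positions whose entries are, modulo $p$, integers of absolute value at most $32$. The answer is a row with a nonzero entry, outside a given class if one is given, or the statement that none exists.
\end{claim}
\begin{proof}
Store the rows in a binary trie, keyed by class and then by name. Consider the set $U$ of rows below a node. By~\eqref{eq:pos}, the sum of the squares of the entries of $c$ over $U$ is
\[
\sum_{s',s''}c_{s'}c_{s''}\sum_{x\in U}\ \sum_{s_1<s',\ s_2<s''}x_{s_1}x_{s_2}.
\]
A two-dimensional range tree at the node returns each inner sum in $\tO(1)$ time. Since $p$ exceeds $32^2|U|$, the total vanishes modulo $p$ iff all entries vanish. The complement of a class is covered by $O(\log m)$ nodes, and we descend from one that has a nonzero total.
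\end{proof}

Three such queries find a split pair, by Observation~\ref{obs:split}. We ask for a nonzero row $x$. Next, we ask for a row $y$ on which the combination of the two columns that vanishes at $x$ is nonzero. If necessary, we then ask for a nonzero row outside the class of $x$. When two classes merge, we relabel the one with fewer rows.

\paragraph{Time Spent in Phase I.}
We store the ports of each level in the structure of Claim~\ref{cl:find}. A wire column has one known nonzero row, so wires need not be stored. Each call to $\Link$ then costs $\tO(1)$ amortized time, and there are $\tO(m)$ calls by Section~\ref{sec:size}. For rule (i), we store the elements of the free lines in the same way, and query them with the ports of level $q-1$.

For rule (ii), view a port as a point in four dimensions, together with one of $O(1)$ sign patterns. By~\eqref{eq:pos}, the odd-level ports that have a nonzero entry with a given even-level port fill $O(1)$ boxes for each sign pattern. These split into $\tO(1)$ dyadic boxes, and each point lies in $\tO(1)$ dyadic boxes. So each dyadic box defines a complete bipartite graph of nonzero entries, and each port lies in $\tO(1)$ of these graphs.

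For each side of each graph, a balanced tree maintains a port of smallest level, and a port of smallest level outside the group of the first. These determine the pair from different groups that has the smallest sum of levels. A heap maintains the minimum over all graphs. By (C2), a bridge exists iff this minimum is $\ell$. When two groups merge, we relabel the one with fewer items.

To form the new blossoms, we take each recorded pair of rank two, and unite its group with the group of one of its nonzero rows. The resulting groups are exactly the trees, and a member of lowest base level supplies the tip. Each blossom keeps a dictionary from levels to classes of ports, and we merge smaller dictionaries into larger ones. A blossom that meets no other part needs no work. So all steps together take $\tO(m)$ time.

We keep the laminar history of the blossoms, the parents, and the tree of calls to $\Link$. A chain is a union of chains and free lines of distinct earlier parts, as in the proof of (C4). So we can list $X(\sigma)$ from the top down, visiting each member of the history and each recorded pair at most once. The child that holds a given port is found by binary search in a preorder numbering. This takes $\tO(m)$ time, and completes the proof of Lemma~\ref{lem:one}.

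\paragraph{Time Spent in Phase II.}
After each success, we delete all remaining vertices of the parts that $\Phi$ touches. By Observation~\ref{obs:flow}, no flow containing $\Phi$ uses them. The wires and incidence matrices of the untouched parts are unaffected by the Schur complements. The next claim describes the remaining entries.

\begin{claim}\label{cl:rebuild}
Let $\sigma$ be the selection of $\Phi$, and let $A'$ be the form of the base $T\triangle X(\sigma)$. Let $x$ be a real row and $c$ a real column of the same index $i$, both in untouched parts. Then their residual entry is $A'(x,c)$.
\end{claim}
\begin{proof}
Put $X=X(\sigma)$. Outside $X$, the form $A'$ is the Schur complement of $A$ with respect to $X$. Hence $A'(x,c)=\pf(\omega_X\wedge x\wedge c)/\pf(\omega_X)$.

Repeat the proof of Lemma~\ref{lem:expand} with $x$ and $c$ as two additional factors. Their weights sum to zero, so it does not matter whether they lie in the same part. The total weight is zero, so only pairs of weight sum zero contribute to either Pfaffian. The constants from (C4) and the determinants $\det D_{i'}$ for $i'\ne i$ cancel. What remains is the Schur complement of $D_i(\sigma)$ at the entry $(x,c)$.
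\end{proof}

Consequently, all residual entries that we query are integers of absolute value at most $4$. After every $\beta$ successes, we list $X(\sigma)$, compute the positions for the base $T\triangle X(\sigma)$, and rebuild the structures of Claim~\ref{cl:find} on the live rows. This takes $\tO(m)$ time.

Between rebuilds, each matrix has at most $2\beta$ new pivot rows and pivot columns. We maintain the inverse of this block in $O(\beta^2)$ time per success and layer. A residual column is then the stored column minus a combination of the new pivot columns. It involves $O(\beta)$ positions, and we compute it in $O(\beta^2)$ time. So each of the $O(m)$ requests for a split pair takes $\tO(\beta^2)$ time. The total is $\tO(m(\beta^2+k/\beta))$, which completes the proof of Lemma~\ref{lem:two}.

{\small
\begin{thebibliography}{BFSW26}
\bibitem[BFSW26]{BFSW26} S. Bhattacharya, E. Farokhnejad, T. Saranurak, H. Wang. Minimum degree spanning tree: $(1+\epsilon,1)$-approximation in near-linear time. arXiv:2607.11413.
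\bibitem[BFW26]{BFW26} S. Bhattacharya, E. Farokhnejad, H. Wang. Additive one approximation for minimum degree spanning tree: Breaking the $O(mn)$ time barrier. arXiv:2602.23448.
\bibitem[BMNT23]{BMNT23} J. Blikstad, S. Mukhopadhyay, D. Nanongkai, T.-W. Tu. Fast algorithms via dynamic-oracle matroids. STOC 2023.
\bibitem[CLL14]{CLL14} H. Y. Cheung, L. C. Lau, K. M. Leung. Algebraic algorithms for linear matroid parity problems. ACM Trans. Algorithms, 2014.
\bibitem[Cun86]{Cun86} W. H. Cunningham. Improved bounds for matroid partition and intersection algorithms. SIAM J. Comput., 1986.
\bibitem[FGM88]{FGM88} M. L. Furst, J. L. Gross, L. A. McGeoch. Finding a maximum-genus graph imbedding. J. ACM, 1988.
\bibitem[Gab17]{Gab17} H. N. Gabow. The weighted matching approach to maximum cardinality matching. Fundam. Inform., 2017.
\bibitem[GK04]{GK04} A. V. Goldberg, A. V. Karzanov. Maximum skew-symmetric flows and matchings. Math. Program., 2004.
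\bibitem[GS85]{GS85} H. N. Gabow, M. Stallmann. Efficient algorithms for graphic matroid intersection and parity. ICALP 1985.
\bibitem[GS86]{GS86} H. N. Gabow, M. Stallmann. An augmenting path algorithm for linear matroid parity. Combinatorica, 1986.
\bibitem[GX96]{GX96} H. N. Gabow, Y. Xu. Efficient theoretic and practical algorithms for linear matroid intersection problems. J. Comput. Syst. Sci., 1996.
\bibitem[HI26]{HI26} K. Hamada, S. Iwata. A shortest augmenting path algorithm for linear matroid parity. arXiv:2610.03030.
\bibitem[HK73]{HK73} J. E. Hopcroft, R. M. Karp. An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs. SIAM J. Comput., 1973.
\bibitem[IK22]{IK22} S. Iwata, Y. Kobayashi. A weighted linear matroid parity algorithm. SIAM J. Comput., 2022.
\bibitem[LU18]{LU18} F. Le Gall, F. Urrutia. Improved rectangular matrix multiplication using powers of the Coppersmith--Winograd tensor. SODA 2018.
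\bibitem[Lov79]{Lov79} L. Lov\'asz. On determinants, matchings, and random algorithms. FCT 1979.
\bibitem[Lov80]{Lov80} L. Lov\'asz. Matroid matching and some applications. J. Combin. Theory Ser. B, 1980.
\bibitem[MV80]{MV80} S. Micali, V. V. Vazirani. An $O(\sqrt{|V|}\,|E|)$ algorithm for finding maximum matching in general graphs. FOCS 1980.
\bibitem[Ter26]{Ter26} T. Terao. Faster graphic matroid parity: Breaking the $nm$ time complexity barrier. arXiv:2611.02287.
\bibitem[UKG88]{UKG88} S. Ueno, Y. Kajitani, S. Gotoh. On the nonseparating independent set problem and feedback set problem for graphs with no vertex degree exceeding three. Discrete Math., 1988.
\end{thebibliography}}

\appendix
\section{Generalization to Linear Matroids: Proof of Theorem~\ref{thm:linear}}\label{app:linear}

Phase I is unchanged. In Phase II we use a slightly richer network, and we do not delete the touched parts.

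\subsection{One Round per Length}

The \textbf{flexible network} has additional entries. Each real row owned by $B_i$ gets a $1$ in the column of the wire from $B_i$ to $B_{i+1}$. Each real column owned by $\bar B_{i+1}$ gets a $1$ in the row of the wire from $\bar B_i$ to $\bar B_{i+1}$.

A flow uses at most one row and one column of each cell. So a used column of a forward wire has exactly one nonzero entry among the used rows, and symmetrically for a used row of a backward wire. Expand the determinants along these rows and columns. This shows that flexible flows are exactly the ordinary flows in which some used wires have one end replaced. The row of a forward wire may be replaced by any real row with the same owner, and the column of a backward wire by any real column with the same owner. In particular, each flexible flow determines a feasible selection.

\begin{lemma}\label{lem:hk}
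Let $\sigma$ be the selection of a blocking flow $\Phi$ of the flexible network. After we apply $X(\sigma)$, every $1$-augmentation has length greater than $\ell$.
\end{lemma}
\begin{proof}
Let $\Phi$ have value $k$, and put $X=X(\sigma)$. Suppose that a $1$-augmentation $Z$ of length at most $\ell$ exists afterwards. By Observation~\ref{obs:compose} and Lemma~\ref{lem:sel}, $X\triangle Z$ has length at least $(k+1)\ell$. So $Z$ is disjoint from $X$, and $X\cup Z$ is a $(k+1)$-augmentation of length $(k+1)\ell$.

Lemma~\ref{lem:sel} gives a feasible selection $\sigma'$ with $2k+2$ roots that contains every part of $\sigma$. In each blossom of $\sigma$, it chooses either the same port or a port of higher level. So the flow of $\sigma'$ contains every cell of $\Phi$. Wherever $\Phi$ uses a different row or column of such a cell, the flow of $\sigma'$ uses a wire end that may be replaced by it. These replacements give a flexible flow that strictly contains $\Phi$, a contradiction.
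\end{proof}

The order therefore increases in every round. Once it exceeds $\sqrt n$, fewer than $\sqrt n$ lines are missing. So there are $O(\sqrt n)$ rounds; these are the phases of Theorem~\ref{thm:linear}.

\subsection{Running Time}

We store $C$ explicitly. Le Gall and Urrutia~\cite{LU18} showed that an $n\times\sqrt n$ matrix and a $\sqrt n\times n$ matrix can be multiplied with $O(n^{2.045})$ operations. Hence an $O(n)\times O(\sqrt n)$ by $O(\sqrt n)\times O(m)$ product costs $\tau:=O(mn^{1.045})$.

\paragraph{Sizes.}
Suppose that a blossom has $b$ items in $T$. For each of its chains $P$, the element $\Gamma(P)$ has a nonzero component of degree at most two. Every pairing uses one element from each side of $T$, so $|P|\le2b+1$. Thus the blossom has $O(b)$ wires and $O(b)$ cells of even depth.

Discard the free lines whose columns are zero. Each $N_i$ then has a \emph{short side}, which consists of wires and of real vectors supported in $T$. The short sides have total size $O(n)$, and the other sides have total size $O(m)$. Moreover, the charging argument of Section~\ref{sec:size}, applied to the items in $T$, shows that only $O(n\log n)$ recorded pairs have even depth.

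\paragraph{Split pairs.}
At the start of a call to $\Link$ or $\Search$ on columns of some $N_i$, we list the nonzero rows of the two columns. During the call, rows only die and classes only merge. By Observation~\ref{obs:split}, it suffices to supply on each request two live rows that are not proportional, and two live rows from different classes.

For each of these two equivalence relations, we scan the list once and keep the skipped rows, which are mutually equivalent, on a stack. On a request, we pop dead rows and advance the scan until it reaches a live row that is not equivalent to the top. This takes time proportional to the number of rows plus the number of requests.

In $\Link$, wires are handled directly. In $\Search$, the residual incidence matrices are submatrices of the original ones. For these, we keep the live columns of each cell in a search tree ordered by class, and answer each request in $\tO(1)$ amortized time.

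\paragraph{Phase I.}
Each of the $\tO(m)$ recorded pairs of odd depth scans $O(n)$ rows. Each of the $\tO(n)$ recorded pairs of even depth scans $O(m)$ rows. When a port is created, we compute its entries with all ports and elements on the other side of $T$. We bucket the nonzero entries between ports by their sum of levels. This implements rules (i) and (ii), so Phase I takes $\tO(mn)$ time per round.

\paragraph{Phase II.}
Let $\beta=\lceil\sqrt n/\ell\rceil$. We store each residual matrix as an explicit matrix minus a sum of at most $2\beta$ products of a column and a row. A residual row or column then costs $O(\beta)$ operations per entry. There are $O(|V_j|)$ calls in layer $V_j$, so the search costs $\tO(mn\beta)$ per round.

After every $\beta$ successes, we add the pending products to the explicit matrices. Placing all short sides as rows, these updates are blocks of a single $O(n)\times2\beta$ by $2\beta\times O(m)$ product, which costs $\tau$.

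The rounds with $D\le\ell<2D$ number at most $\min(D,n/D)$, and have total value at most $n/D$. So they cost $\tO(mn^{1.5}+\tau\sqrt n)$ together.

\paragraph{Updating $C$.}
Applying an augmentation with $s$ elements takes one inversion of order at most $s$ and $O(1)$ products of inner dimension at most $s$. Inversion reduces to multiplication, so this costs $\tO(\lceil s/\sqrt n\rceil\,\tau)$. A round of value $k$ has $s=O(k\ell)$, and $\ell\le n/f$ when $f$ lines are missing. So the values of $s$ sum to $O(\sum_f n/f)=O(n\log n)$, and all updates together cost $\tO(\tau\sqrt n)$.

Computing the initial matrix $C$ by fast Gaussian elimination costs $O(mn^{1.38})$. The total is $\tO(mn^{1.545})$.

It remains to absorb the logarithmic factors, which depend on $m$. They arise only from bookkeeping with search trees and merging by size, which takes $\tO(m)$ time per round, and from factors polylogarithmic in $n$. If $\log m\le n^{\varepsilon}$ for a sufficiently small constant $\varepsilon>0$, the total is $O(mn^{1.55})$.

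Otherwise we first shrink the instance. View each line $\{b,c\}$ as the bivector $b\wedge c$, and keep a maximal linearly independent set of these bivectors, which has at most $n^2$ members. A set of lines is a matching iff the wedge of its bivectors is nonzero, so multilinearity shows that this preserves the optimum. The reduction is a Gaussian elimination that costs $mn^{O(1)}$ operations. This is within the claimed bound up to a factor polylogarithmic in $m$, because $n\le(\log m)^{1/\varepsilon}$ in this case. Thus the bound $O(mn^{1.55})$ of Theorem~\ref{thm:linear} holds as stated whenever $\log m\le n^\varepsilon$, and in particular for all $m$ polynomial in $n$. For larger $m$ it should be read as $\tO(mn^{1.55})$. \qed

\end{document}
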